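\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Every K-amenable group has $\gamma=1$}
\author{Claude}
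\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
We prove that every second countable locally compact K-amenable group has a Gamma-element equal to one. Such a group therefore satisfies the Baum-Connes conjecture with coefficients. More generally, a Fredholm representation which is weakly contained in the regular representation always acts locally nilpotently on the kernel and the cokernel of the assembly map. We also show that a countable torsion-free group has a Gamma-element if and only if its reduced $C^*$-algebra carries a Fredholm module of index one. No geometric hypothesis on the group is needed. The proper algebra used in the proof is the classical limit of the tensor powers of a single Fredholm representation.

\medskip
\noindent{\bf Keywords:} Kasparov theory, K-amenability, Gamma-element, Baum-Connes conjecture, tempered representations, mean field limit.

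\medskip
\noindent{\bf AMS Classification:} 19K35, 46L80, 22D25.

\section{Introduction}

A locally compact group $G$ is amenable exactly when its trivial representation is weakly contained in its regular representation $\lambda$. Cuntz \cite{Cu} discovered that free groups satisfy this condition up to homotopy, and Julg and Valette \cite{JV} carried his idea over to non-discrete groups. The homotopy takes place in Kasparov's ring
\begin{equation}
R(G)\,=\,KK^G(\C,\C),
\end{equation}
whose elements are classes of Fredholm operators which intertwine two unitary representations up to compact operators. Call such a class {\bf tempered} if the two representations can be chosen weakly contained in $\lambda$. The group is {\bf K-amenable} if $1\in R(G)$ is tempered. In that case the full and the reduced crossed product of any $G$-$C^*$-algebra have the same $K$-theory.

This says that two $K$-groups coincide, but not what they are. Their value is predicted by the Baum-Connes conjecture with coefficients \cite{BCH}, according to which the assembly map
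\begin{equation}\label{assembly}
\mu:\,K_*^{top}(G,B)\,\longrightarrow\,K_*(B\rtimes_rG)
\end{equation}
should be bijective. The conjecture is false in general \cite{HLS}, \cite{OA}, but it holds for large classes of groups. The principal tool is Kasparov's Dirac-dual Dirac method \cite{Ka2}. From an action of $G$ on a suitable space it produces an idempotent $\gamma\in R(G)$. The existence of $\gamma$ makes $\mu$ split injective, and the equation $\gamma=1$ makes it bijective.

This equation was established for $SO(n,1)$ by Kasparov \cite{Ka1}, for groups acting properly on trees by Julg and Valette \cite{JV}, and for $SU(n,1)$ by Julg and Kasparov \cite{JK}. Higson and Kasparov \cite{HK} finally proved it for all groups which act properly and isometrically on a Hilbert space, and in particular for amenable groups. In all these cases K-amenability is obtained as a consequence, see \cite{Tu}.

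On the other hand $\gamma\neq1$ for non-compact groups with Property $(T)$. For infinite hyperbolic groups with this property, Skandalis \cite{Sk} showed that even the image of $\gamma$ in $KK(C^*_r\Gamma,C^*_r\Gamma)$ differs from $1$. Puschnigg \cite{Pu} deduced from Lafforgue's theorem \cite{La} that the bivariant Chern-Connes character does not see this difference. These negative results all rest on the Kazhdan projection, which is an obstruction to K-amenability.

One is led to ask whether there is any other obstruction. Does K-amenability alone force $\gamma=1$, or at least the Baum-Connes conjecture? The difficulty is that the hypothesis supplies no space for the group to act on, so that not even the existence of $\gamma$ is apparent. Our main result answers the question. Gamma-elements are understood in the sense of Meyer and Nest \cite{MN}, which is recalled in section 2.

\begin{theorem}\label{intro1}
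Let $G$ be a second countable locally compact group. If $G$ is K-amenable, then it has a Gamma-element and
\begin{equation}
\gamma\,=\,1\,\in\,R(G).
\end{equation}
In particular $G$ satisfies the Baum-Connes conjecture with coefficients. For countable discrete groups, K-amenability is equivalent to $\gamma=1$.
\end{theorem}

The same method decides when a Gamma-element exists.

\begin{theorem}\label{intro2}
If $R(G)$ contains a tempered class whose restriction to every compact subgroup is invertible, then $G$ has a Gamma-element. For countable discrete groups the converse holds. In particular, a countable torsion-free group $\Gamma$ has a Gamma-element if and only if $C^*_r\Gamma$ carries an even Fredholm module of index one.
\end{theorem}

Both theorems come from a property of tempered classes which holds for all groups.

\begin{theorem}\label{intro3}
Let $G$ be a second countable locally compact group and let $x\in R(G)$ be tempered. Then, for every separable $G$-$C^*$-algebra $B$, each element of the kernel and of the cokernel of (\ref{assembly}) is annihilated by a power of $x$.
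\end{theorem}

The idea is the law of large numbers. A tempered class can be represented by an unbounded operator $D$ on a multiple of $L^2(G)$, which we regard as the state space of a particle moving in $G$. The position of the particle need not commute with $D$ in any sense. The class $x^n$ describes $n$ such particles and is represented by $n^{-1/2}(D_1+\dots+D_n)$. As the summands anticommute, this operator is almost invariant uniformly in $n$. The empirical distribution of the particles commutes with its resolvent in the limit $n\to\infty$, and at bounded energy that distribution is tight. The limit algebra is therefore fibred over a space of measures on $G$, on which $G$ acts properly. A formal argument with double sums then converts this asymptotic information into an identity in $KK^G$.

The commutativity of averaged observables is familiar from mean field theory \cite{St}, \cite{RW}, and their odd counterparts occur in Hudson's central limit theorem \cite{Hu}. Our limit algebra is a field of Clifford algebras, like the algebra used by Higson and Kasparov. We use neither their theorem nor Bott periodicity in infinite dimensions, so that their result for amenable groups is reproved along the way. Nishikawa \cite{Ni} splits the assembly map by means of a single Fredholm representation, which he assumes to be local with respect to a proper space. Here locality is created by the tensor powers. Emerson and Meyer \cite{EM} gave a criterion of a different kind, in terms of coarse geometry, for the existence of $\gamma$. The easy converse in theorem \ref{intro2} is known, compare \cite{EN}.

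\section{The Gamma-element}

Throughout, $G$ is a second countable locally compact group with a left Haar measure. Hilbert spaces are separable. The objects of the Kasparov category $KK^G$ are the separable, trivially graded $G$-$C^*$-algebras.

We use the following structure \cite{MN}, section 2. The category $KK^G$ is triangulated, and $c_0$-direct sums are countable coproducts in it. An extension with an equivariant completely positive contractive section gives an exact triangle. The minimal tensor product is a symmetric monoidal structure which is exact and preserves countable coproducts. So each $x\in R(G)$ acts on every object, and this action, also written $x$, commutes with all morphisms. The functors $A\mapsto K_*(A\rtimes_rG)$ and $A\mapsto K_*(A\rtimes G)$ are homological and preserve countable direct sums.

An object is {\bf weakly contractible} if it is isomorphic to zero in $KK^H$ for every compact subgroup $H\subset G$. This property passes to cones, to countable sums and to tensor products with arbitrary objects. Let $\CI$ be the localizing subcategory generated by the algebras induced from compact subgroups. An algebra $Q$ is {\bf proper} if there are a second countable locally compact proper $G$-space $Y$ and an equivariant nondegenerate homomorphism from $C_0(Y)$ to the center of the multiplier algebra of $Q$.

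\begin{theorem}[Meyer-Nest \cite{MN}, section 4, Theorem 5.2, Corollary 7.3]\label{MN}
\mbox{}
\begin{itemize}
\item[a)] There is an exact triangle
\begin{equation}\label{dirac}
\sP\,\overset{\sd}{\longrightarrow}\,\C\,\longrightarrow\,\sN\,\longrightarrow\,\sP[1]
\end{equation}
with $\sP\in\CI$ and $\sN$ weakly contractible.
\item[b)] Proper algebras belong to $\CI$. If $A$ is weakly contractible and $Q\in\CI$, then $A\otimes Q\simeq0$.
\item[c)] The assembly map (\ref{assembly}) is naturally isomorphic to the map
$$K_*((\sP\otimes B)\rtimes_rG)\,\longrightarrow\,K_*(B\rtimes_rG)$$
induced by $\sd$.
\end{itemize}
\end{theorem}

\begin{definition}[\cite{MN}, section 8]
The group $G$ {\bf has a Gamma-element} if there is $\eta\in KK^G(\C,\sP)$ with $\eta\circ\sd=1_{\sP}$. One then puts $\gamma=\sd\circ\eta\in R(G)$.
\end{definition}

This agrees with Kasparov's element whenever the classical construction applies. The statement that $\gamma$ exists and equals $1$ means that $\sd$ is invertible, or equivalently that $\sN\simeq0$. It is also called the strong Baum-Connes conjecture.

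\section{Tempered Fredholm representations\\(after D.~Voiculescu)}

Let $T$ be a bounded operator between the spaces of two unitary representations $\pi_+$ and $\pi_-$, and put $g(T)=\pi_-(g)T\pi_+(g)^{-1}$. We call $T$ {\bf almost equivariant} if $g\mapsto g(T)-T$ is a norm continuous map with compact operators as values. Compact operators are almost equivariant, and so are sums, products and adjoints of almost equivariant operators. A class in $R(G)$ is given by a triple $(\pi_+,\pi_-,T)$ with $T$ almost equivariant and unitary modulo compact operators.

We write $\pi^\infty$ for the countably infinite multiple of $\pi$. We fix compact sets $K_1\subset K_2\subset\dots$ whose interiors cover $G$. We shall use the following fact twice (\cite{Ka2}, Lemma 1.4 and its proof). If $q_k$ are finite rank projections increasing to $1$ on the space of a unitary representation, then for all $n$, $k$ and $\epsilon>0$ there is a convex combination $u$ of $q_k,q_{k+1},\dots$ with $\|g(u)-u\|\le\epsilon$ for $g\in K_n$.

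For discrete groups the next lemma is a case of Voiculescu's theorem \cite{Vo}. Arveson's proof \cite{Ar} works in general, and we include it.

\begin{lemma}\label{voic}
Let $\sigma\cong\sigma\oplus\sigma$ be a unitary representation weakly contained in $\lambda$. Then there is an almost equivariant unitary from $\sigma\oplus\lambda^\infty$ to $\lambda^\infty$.
\end{lemma}

\begin{proof}
Taking square roots of the successive differences of a quasi-invariant approximate unit, we find positive finite rank operators $d_n$ on $\cH_\sigma$ with $\sum d_n^2=1$ and $\|g(d_n)-d_n\|\le2^{-n}$ for $g\in K_n$, $n\geq2$.

Fix $n$ and $\epsilon>0$. Choose a finite rank projection $p$ with $pd_n=d_n$ such that $\|p\sigma(g)\xi\|^2\geq1-\epsilon$ for all $g\in K_n$ and all unit vectors $\xi$ in the range of $d_n$. By weak containment there is a partial isometry $W:\cH_\sigma\to\cH_{\lambda^\infty}$ with $W^*W=p$ and
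$$\|W^*\lambda^\infty(g)W-p\sigma(g)p\|\le\epsilon\qquad(g\in K_n).$$
(Decompose $\sigma$ into cyclic representations and approximate the coefficients of the cyclic vectors uniformly on a large compact set, \cite{BHV}, Appendix F.) For $g$ and $\xi$ as before,
$$\|\lambda^\infty(g)W\xi-W\sigma(g)\xi\|^2\,\le\,1-\|p\sigma(g)\xi\|^2+2\epsilon\,\le\,3\epsilon .$$
For $\epsilon$ small we obtain an operator $W_n=W$ with
$$\|\lambda^\infty(g)W_nd_n-W_nd_n\sigma(g)\|\le2^{1-n}\qquad(g\in K_n,\ n\geq2).$$
The isometry $V\xi=(W_nd_n\xi)_n$ from $\sigma$ to $(\lambda^\infty)^\infty\cong\lambda^\infty$ is therefore almost equivariant. If $J:\sigma\oplus\sigma\to\sigma$ is an equivariant unitary, then
$$(\xi,\zeta)\,\mapsto\,VJ(\xi,V^*\zeta)+(1-VV^*)\zeta$$
is the required unitary.
\end{proof}

From now on $\cH=L^2(G)\otimes(\ell^2\oplus\ell^2)$, with the left regular representation and with the grading operator $\varepsilon=1\oplus(-1)$. The algebra $C_0(G)$ acts covariantly on $\cH$ by even multiplication operators.

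\begin{prop}\label{unbounded}
Let $x\in R(G)$ be tempered. There are an odd self-adjoint operator $D$ on $\cH$ and even finite rank projections $q_k$ increasing to $1$ such that the following holds.
\begin{itemize}
\item[a)] $D$ has compact resolvent and commutes with every $q_k$.
\item[b)] $g(D)=D+\kappa_g$ for $g\in G$, where $g\mapsto\kappa_g$ is a norm continuous map to the odd self-adjoint compact operators.
\item[c)] $D(1+D^2)^{-1/2}$ represents $x$.
\end{itemize}
\end{prop}

\begin{proof}
Represent $x$ by $(\pi_+,\pi_-,T)$ with $\pi_\pm$ weakly contained in $\lambda$. After adding degenerate triples we may assume that both representations equal $\sigma\oplus\lambda^\infty$, with $\sigma$ as in lemma \ref{voic}. Let $U$ be the unitary of that lemma. Conjugation by the almost equivariant unitaries
$$\begin{pmatrix}\cos t&-\sin t\;U^*\\ \sin t\;U&\cos t\end{pmatrix},\qquad 0\le t\le\pi/2,$$
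is an operator homotopy from $T\oplus1$ to $1\oplus UTU^*$. So $x$ is represented on $\cH$. By polar decomposition it is represented by an almost equivariant odd self-adjoint partial isometry $F$ with finite dimensional kernel.

Choose even finite rank projections $q_k$ which commute with $F$ and increase to $1$. Choose convex combinations $u_n$ of $q_n,q_{n+1},\dots$ such that
$$\|g(u_n)-u_n\|\le2^{-n},\qquad\|(1-u_n)(g(F)-F)\|\le2^{-n}\qquad(g\in K_n).$$
On the range of $q_k-q_{k-1}$ the sum $\sum_n(1-u_n)$ is a finite scalar $h_k$, and $h_k\to\infty$. Let $D$ be the self-adjoint operator which equals $h_kF$ on this range. Then a) and c) hold. The compact operators
$$g\big((1-u_n)F\big)-(1-u_n)F\,=\,(u_n-g(u_n))\,g(F)+(1-u_n)(g(F)-F)$$
depend continuously on $g$ and have norm at most $2^{1-n}$ on $K_n$. Let $\kappa_g$ be their sum. The partial sums of $\sum(1-u_n)F$ converge to $D$ in the strong resolvent sense, so b) follows.
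\end{proof}

\section{Tensor powers and their classical limit}

We fix a tempered class $x$ and keep the notations of proposition \ref{unbounded}. An operator $a$ on $\cH$ is called {\bf finite} if $a=q_kaq_k$ for some $k$. The finite operators are dense in $\cK(\cH)$.

Let $\cH_n=\cH^{\otimes n}$, $n\geq1$, with the diagonal action of $G$ and the grading operator $\varepsilon_n=\varepsilon^{\otimes n}$. For an even operator $a$ and an odd operator $b$ on $\cH$ put
$$a_{(j)}=1\otimes\dots\otimes1\otimes a\otimes1\otimes\dots\otimes1,\qquad
b_{(j)}=\varepsilon\otimes\dots\otimes\varepsilon\otimes b\otimes1\otimes\dots\otimes1,$$
with $a$ and $b$ in position $j$.

\begin{definition}
For $a$ even and $b$ odd we put
\begin{equation}
m_n(a)\,=\,\frac1n\sum_{j=1}^na_{(j)},\qquad c_n(b)\,=\,\frac1{\sqrt n}\sum_{j=1}^nb_{(j)} .
\end{equation}
\end{definition}

Both maps are equivariant and preserve adjoints. The map $m_n$ is unital and completely positive. Operators in different positions commute, unless both are odd, in which case they anticommute. Writing $\{b,b'\}=bb'+b'b$ we get
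\begin{align}
[m_n(a),m_n(a')]&=\tfrac1n\,m_n([a,a']),\label{r1}\\
[m_n(a),c_n(b)]&=\tfrac1n\,c_n([a,b]),\label{r2}\\
\{c_n(b),c_n(b')\}&=m_n(\{b,b'\}).\label{r3}
\end{align}
By (\ref{r3}) one has $\|c_n(b)\|\le\|b\|$ for self-adjoint $b$, and $\|c_n(b)\|\le2\|b\|$ in general.

The subspace $\cH_n^{fin}=\bigcup_k(q_k\cH)^{\otimes n}$ is a union of finite dimensional subspaces invariant under $c_n(D)$. Let $\bD_n$ be the self-adjoint closure of $c_n(D)$ on it. The identities (\ref{r1})--(\ref{r3}) remain valid on $\cH_n^{fin}$ if each argument is a finite operator or a power of $D$. In particular
\begin{equation}\label{square}
\bD_n^2\,=\,m_n(D^2),
\end{equation}
and $\bD_n$ has compact resolvent. The algebraic tensor power of the domain of $D$ is a $G$-invariant core for $\bD_n$, so that
\begin{equation}\label{gD}
g(\bD_n)\,=\,\bD_n+c_n(\kappa_g).
\end{equation}
Up to a positive factor, $\bD_n$ is the usual unbounded representative of the exterior Kasparov product \cite{BJ}. It therefore represents $x^n\in R(G)$.

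We now consider all $n$ at once. Omitting the index $n$ means that we form the corresponding sequence, and functions of $\bD$ are taken componentwise. Thus $m(a)$, $c(b)$, $\varepsilon$ and
\begin{equation}
r=(\bD+i)^{-1},\qquad w=(1+\bD^2)^{-1},\qquad v=\bD w
\end{equation}
are elements of $\prod_n\cL(\cH_n)$, and $r=v-iw$.

\begin{definition}
Let $\cI=\bigoplus_n\cK(\cH_n)$. Let $\cB\subset\prod_n\cL(\cH_n)$ be the unital $C^*$-algebra generated by
\begin{itemize}
\item $\cI$, $\varepsilon$ and $r$,
\item the elements $m(a)$, where $a\in C_0(G)$ or $a$ is an even compact operator,
\item the elements $c(b)$, where $b$ is an odd compact operator.
\end{itemize}
Let $\cE$ be the closed ideal of $\cB$ generated by $\cI$ and $r$, and put $\cQ=\cE/\cI$.
\end{definition}

These algebras are separable, and we regard them as trivially graded. The ideal $\cE$ consists of sequences of compact operators and contains $\varphi(\bD)$ for all $\varphi\in C_0(\R)$.

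\begin{lemma}\label{action}
The algebras $\cB$ and $\cE$ are $G$-invariant, and $G$ acts continuously on them.
\end{lemma}

\begin{proof}
For real $t$ with $|t|>\|\kappa_g\|$, equation (\ref{gD}) gives the norm convergent expansion
$$(g(\bD)+it)^{-1}\,=\,(\bD+it)^{-1}\sum_{k\geq0}\big(-c(\kappa_g)(\bD+it)^{-1}\big)^k\,\in\,\cE .$$
Hence $\varphi(g(\bD))\in\cE$ for all $\varphi\in C_0(\R)$, and in particular $g(r)\in\cE$. The set of the remaining generators is invariant. The resolvent identity gives $\|g(r)-h(r)\|\le\|\kappa_g-\kappa_h\|$. The continuity on the other generators follows from the bounds for $m_n$ and $c_n$.
\end{proof}

The next proposition is the law of large numbers that we need. The symbol $\equiv$ denotes equality modulo sequences whose norms tend to zero. On $\cB$ this is equality modulo $\cI$: an element of $\cB$ is a limit of polynomials in the generators, but its components need not be compact, and so we distinguish the two notions by letting $\overline{\cB}$ denote the image of $\cB$ in $\prod_n\cL(\cH_n)/\bigoplus_n\cL(\cH_n)$ and working in $\overline{\cB}$. Since $\cE$ consists of sequences of compact operators, its image there is $\cQ$. Thus $\cQ$ is an ideal of $\overline{\cB}$.

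\begin{prop}\label{center}
Let $\cZ\subset\overline{\cB}$ be the unital $C^*$-algebra generated by $w$ and by the generators $m(a)$. Then $\cZ$ is central in $\overline{\cB}$. Moreover
\begin{equation}\label{r4}
\{v,c(b)\}\,\equiv\,m(\{D,b\})\,w
\end{equation}
for every finite odd operator $b$.
\end{prop}

\begin{proof}
Let $a$ be a bounded even operator. The element $m(a)$ commutes with $\varepsilon$. By (\ref{r1}) and (\ref{r2}) it commutes in $\overline{\cB}$ with all $m(a')$ and $c(b)$. We show that it commutes with $r$.

If $a$ is finite, then $[m_n(a),\bD_n]=\frac1nc_n([a,D])$ by (\ref{r2}), and so
$$\|[m_n(a),r_n]\|\,\le\,\tfrac2n\,\|[a,D]\|\,\longrightarrow\,0.$$
Now let $a$ be any even self-adjoint contraction, and let $R>0$. Choose $q=q_k$ with $R(1-q)\le D^2$. By (\ref{square}),
\begin{equation}\label{markov}
m_n(1-q)\,\le\,R^{-1}\bD_n^2 .
\end{equation}
Write $a-qaq=a_1+a_2$ with $a_1=a(1-q)$ and $a_2=(1-q)aq$. Then $a_1^*a_1\le1-q$ and $a_2a_2^*\le1-q$. The Schwarz inequality for $m_n$, together with (\ref{r1}), gives
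\begin{align*}
m_n(a_1)^*m_n(a_1)&\le m_n(1-q),\\
m_n(a_2)^*m_n(a_2)&\le m_n(a_2)m_n(a_2)^*+\tfrac2n\,\le\,m_n(1-q)+\tfrac2n .
\end{align*}
By (\ref{markov}) it follows that
$$\limsup_n\|m_n(a-qaq)\,r_n\|\,\le\,2R^{-1/2}.$$
The same holds with $r_n^*$ in place of $r_n$, and hence, taking adjoints, for $r_n\,m_n(a-qaq)$. As $qaq$ is finite, we get $\limsup_n\|[m_n(a),r_n]\|\le4R^{-1/2}$. Since $R$ is arbitrary, $m(a)$ commutes with $r$, and also with $r^*$. So the generators $m(a)$ are central.

The element $w$ commutes with $\varepsilon$, $r$ and $r^*$. For finite odd $b$, equations (\ref{square}) and (\ref{r2}) give
\begin{equation}\label{wc}
[w_n,c_n(b)]\,=\,-\tfrac1n\,w_n\,c_n([D^2,b])\,w_n .
\end{equation}
This tends to zero, so $w$ is central. Finally, by (\ref{r3}),
$$\{v_n,c_n(b)\}\,=\,\bD_n[w_n,c_n(b)]+m_n(\{D,b\})\,w_n,$$
and the first term tends to zero by (\ref{wc}), because $\|\bD_nw_n\|\le1$.
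\end{proof}

In particular $w\overline{\cB}$ is dense in $\cQ$, so that $w\cB+\cI$ is dense in $\cE$.

Evaluation at $n$ maps $\cE$ onto $\cK(\cH_n)$. Composing with the equivariant Morita equivalence $\cH_n$ we obtain classes $ev_n\in KK^G(\cE,\C)$.

\begin{prop}\label{xi}
There is a class $\xi\in KK^G(\C,\cE)$ with $ev_n\circ\xi=x^n$ for all $n\geq1$.
\end{prop}

\begin{proof}
Put $\bF=\bD(1+\bD^2)^{-1/2}$. Since $\bF w\in\cE$ and $w\cB+\cI$ is dense in $\cE$, the self-adjoint sequence $\bF$ is a multiplier of $\cE$. View $\cE$ as a Hilbert module over itself, graded by left multiplication by the invariant symmetry $\varepsilon$. Then $\bF$ is odd and $1-\bF^2=w\in\cE$. For real $t$ one has
$$t(1+t^2)^{-1/2}\,=\,\frac1\pi\int_0^\infty\sum_\pm\big(t\pm i\sqrt{1+s^2}\big)^{-1}ds .$$
Together with (\ref{gD}) this yields
$$g(\bF)-\bF=-\frac1\pi\int_0^\infty\sum_\pm\big(g(\bD)\pm i\sqrt{1+s^2}\big)^{-1}c(\kappa_g)\big(\bD\pm i\sqrt{1+s^2}\big)^{-1}ds .$$
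The integral converges in norm and lies in $\cE$. The same formula gives $\|g(\bF)-h(\bF)\|\le\|\kappa_g-\kappa_h\|$. So $(\cE,\bF)$ is an equivariant Kasparov module. Its image under $ev_n$ is $(\cH_n,\bF_n)$, which represents $x^n$.
\end{proof}

\section{Properness of the limit algebra}

Let $\overline Y$ be the compact metrizable space of positive Radon measures on $G$ of mass at most $1$, with the vague topology. Following Kasparov and Skandalis \cite{KS} we consider the open invariant subset
\begin{equation}
Y\,=\,\{\nu\in\overline Y\,:\ \nu(G)>1/2\}.
\end{equation}
The action of $G$ on $Y$ is proper. Indeed, for every compact $L\subset Y$ there is a compact $K\subset G$ with $\nu(K)>1/2$ for all $\nu\in L$. If $gL$ meets $L$, then $gK$ meets $K$.

We have $\cH_n=L^2(G^n)\otimes(\ell^2\oplus\ell^2)^{\otimes n}$. For $\varphi\in C(\overline Y)$ let $\theta_n(\varphi)$ be the multiplication by
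\begin{equation}
(g_1,\dots,g_n)\,\mapsto\,\varphi\Big(\frac1n\sum_{j=1}^n\delta_{g_j}\Big).
\end{equation}
This defines an equivariant unital homomorphism $\theta=(\theta_n)$. For $f\in C_0(G)$ put $\hat f(\nu)=\int f\,d\nu$. Then $\theta(\hat f)=m(f)$. The functions $\hat f$ generate the unital $C^*$-algebra $C(\overline Y)$. Hence $\theta$ takes values in $\cB$, and by proposition \ref{center} its image in $\overline{\cB}$ is central. So $C(\overline Y)$ acts on $\cQ$ by central multipliers.

\begin{prop}\label{proper}
The algebra $\cQ$ is proper.
\end{prop}

\begin{proof}
We have to show that $C_0(Y)\cQ$ is dense in $\cQ$. Let $R>0$ and choose $q$ as in (\ref{markov}). Since $q$ has finite rank, there is $f\in C_c(G)$ with $0\le f\le1$ and $\|q(1-f)q\|\le R^{-1}$. Then
$$1-f\,\le\,2q(1-f)q+2(1-q)(1-f)(1-q)\,\le\,2R^{-1}+2(1-q),$$
and so $1-m_n(f)\le2R^{-1}(1+\bD_n^2)$. The function $\varphi=\max(0,3\hat f-2)$ is supported in the compact subset $\{\hat f\geq2/3\}$ of $Y$, and $0\le1-\varphi\le3(1-\hat f)$. Therefore
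$$\|(1-\theta(\varphi))\,r\|^2\,\le\,\|r^*(1-\theta(\varphi))\,r\|\,\le\,6R^{-1}.$$
Thus the closed ideal $\overline{C_0(Y)\cQ}$ of $\overline{\cB}$ contains $r$, which generates $\cQ$.
\end{proof}

\begin{lemma}\label{nuclear}
The algebra $\cQ$ is nuclear.
\end{lemma}

\begin{proof}
The algebra $\overline{\cB}$ is generated by its central subalgebra $\cZ$ and by the self-adjoint elements $\varepsilon$, $v$ and $c(b)$, with $b$ finite, odd and self-adjoint. All anticommutators of these elements lie in $\cZ$. This follows from (\ref{r3}), (\ref{r4}) and
$$\varepsilon^2=1,\qquad v^2=w-w^2,\qquad\{\varepsilon,v\}=\{\varepsilon,c(b)\}=0 .$$
In the fibre of $\overline{\cB}$ over a character of $\cZ$ the anticommutators are scalars. Finitely many of the generators then generate a finite dimensional algebra, so the fibre is an AF algebra.

Let $B$ be any $C^*$-algebra. An irreducible representation of $\overline{\cB}\otimes_{max}B$ is scalar on $\cZ$. It thus factors through the tensor product of a fibre with $B$, and is continuous for the minimal norm. So $\overline{\cB}$ is nuclear, and so is its ideal $\cQ$.
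\end{proof}

\begin{prop}\label{split}
The extension
\begin{equation}\label{ext}
0\,\to\,\cI\,\to\,\cE\,\to\,\cQ\,\to\,0
\end{equation}
has an equivariant completely positive contractive section.
\end{prop}

\begin{proof}
By lemma \ref{nuclear} and the Choi-Effros lifting theorem \cite{CE} there is a completely positive contractive section $s$. We average it with cutoff functions.

Take a locally finite open cover $(U_i)$ of $G\backslash Y$ and a subordinate partition of unity $(\rho_i)$ with compact supports. Since $Y$ is proper, there are nonnegative $\alpha_i,\beta_i\in C_c(Y)$, supported over $U_i$, with
$$\int_Gg(\alpha_i^2)\,dg=\rho_i,\qquad\beta_i\le1,\qquad\beta_i\alpha_i=\alpha_i .$$
For $p$ in the dense invariant ideal $C_c(Y)\cQ$ put
\begin{equation}
s'(p)\,=\,\sum_i\int_Gg\Big(\theta(\alpha_i)\;s\big(\beta_i\,g^{-1}(p)\big)\;\theta(\alpha_i)\Big)\,dg .
\end{equation}
Only finitely many terms are nonzero, and their integrands are continuous with compact support. So $s'(p)\in\cE$. Its image in $\cQ$ is $\sum_i\int g(\alpha_i^2\beta_i)\,p\,dg=p$. The map $s'$ is equivariant by left invariance of the Haar measure. It is completely positive because the $\beta_i$ are positive and central. For $p\geq0$ one has $s'(p)\le\|p\|$, because $\sum_i\int g(\alpha_i^2)\,dg=1$. So $s'$ extends to the required section.
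\end{proof}

\section{The powers of a tempered class}

In this section we prove the following theorem, from which all our results are derived.

\begin{theorem}\label{nil}
Let $x\in R(G)$ be tempered and let $A$ be weakly contractible.
\begin{itemize}
\item[a)] Every element of $K_*(A\rtimes_rG)$ or of $K_*(A\rtimes G)$ is annihilated by a power of $x$.
\item[b)] If $x$ acts invertibly on $A$, then $A\simeq0$.
\item[c)] If $x$ acts invertibly on an object $B$, then $KK^G_*(A,B)=0$.
\end{itemize}
\end{theorem}

We need two preparations. Let $\iota_n$ and $p_n$ denote the inclusions and the projections of a direct sum $\bigoplus_{n\geq1}A$.

\begin{prop}\label{z}
For weakly contractible objects $A$ there are morphisms
\begin{equation}
z_A:\,A\,\longrightarrow\,\bigoplus_{n\geq1}A
\end{equation}
which are natural with respect to all morphisms of $KK^G$ and satisfy $p_n\circ z_A=x^n$.
\end{prop}

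\begin{proof}
By proposition \ref{split} the extension (\ref{ext}) gives an exact triangle. By proposition \ref{proper} and theorem \ref{MN} b) we have $A\otimes\cQ\simeq0$. So the inclusion $i:\cI\to\cE$ induces an isomorphism $A\otimes\cI\simeq A\otimes\cE$. The Morita equivalences $\cH_n$ identify $\cI$ with $\bigoplus_n\C$ in such a way that $ev_n\circ i=p_n$. With $\xi$ as in proposition \ref{xi}, put
$$z_A\,=\,(1_A\otimes i)^{-1}\circ(1_A\otimes\xi).$$
This is natural in $A$, and $p_n\circ z_A=1_A\otimes(ev_n\circ\xi)=x^n$.
\end{proof}

The functor $KK^G(A,-)$ need not commute with direct sums. So one cannot conclude that the components $x^n$ of $z_A$ vanish for large $n$. The following variant of the Eilenberg swindle serves as a substitute. It uses a matrix whose sum by rows differs from its sum by columns.

\begin{lemma}\label{fubini}
Let $A$ be weakly contractible. If $x$ acts invertibly on $A$, then $1_A=0$.
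\end{lemma}

\begin{proof}
The object $A'=\bigoplus_{i\geq1}A$ is weakly contractible. Let
$$f:\ \bigoplus_{j\geq1}A'=\bigoplus_{j\geq1}\bigoplus_{i\geq1}A\,\longrightarrow\,A$$
be the morphism with components
\begin{equation}
f_{ij}\,=\,(\delta_{i,j}-\delta_{i+1,j})\;x^{-i-j}.
\end{equation}
Each row and each column of this matrix has finite support. A morphism from $\bigoplus_nA$ to $A$ with finitely many nonzero components $f_n$ equals $\sum f_n\circ p_n$. Its composite with $z_A$ is therefore $\sum f_nx^n$.

Naturality of $z$ with respect to $\iota_i:A\to A'$ gives
$$f\circ z_{A'}\circ\iota_i\,=\,f\circ\Big(\bigoplus_j\iota_i\Big)\circ z_A\,=\,\sum_jf_{ij}\,x^j\,=\,0$$
for every $i$. Hence $f\circ z_{A'}=0$. On the other hand, the $j$-th component of $f\circ\bigoplus_jz_A$ is
$$\sum_if_{ij}\,x^i\,=\,\delta_{j,1}\,x^{-1}.$$
Naturality of $z$ with respect to $z_A:A\to A'$ now yields
$$0\,=\,f\circ z_{A'}\circ z_A\,=\,f\circ\Big(\bigoplus_jz_A\Big)\circ z_A\,=\,x^{-1}\circ p_1\circ z_A\,=\,1_A .\qedhere$$
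\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
a) The map induced by $z_A$ sends a class $y$ to the element $(x^ny)_n$ of an algebraic direct sum of $K$-groups. So $x^ny=0$ for large $n$.

b) This is lemma \ref{fubini}.

c) Let $S$ be the endomorphism of $\bigoplus_nA$ with $S\circ\iota_n=\iota_{n+1}\circ x$, and let $T$ be a cone of $1-S$. This mapping telescope is weakly contractible. We claim that $x$ acts invertibly on it. Choose an exact triangle
$$\C\,\overset{x}{\longrightarrow}\,\C\,\overset{k}{\longrightarrow}\,C\,\overset{\partial}{\longrightarrow}\,\C[1].$$
We have $x\circ k=k\circ x=0$, so the action of $x$ on $C$ factors through $\partial$. As $\partial\circ x=x\circ\partial=0$, the action of $x^2$ on $C$ is zero. Thus $1_C\otimes S$ has square zero, and $1_C\otimes(1-S)$ is invertible. This means $C\otimes T\simeq0$, which is the claim.

By b) we get $T\simeq0$, so $1-S$ is invertible. Let $b:A\to B[l]$ be a morphism, $l\in\Z$. The morphism $f:\bigoplus_nA\to B[l]$ with components $x^{-n}\circ b$ satisfies $f\circ(1-S)=0$. So $f=0$, and $b=0$.
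\end{proof}

\begin{proof}[Proof of Theorem \ref{intro3}]
Tensor (\ref{dirac}) with $B$ and use theorem \ref{MN} c). In the resulting exact sequence of $R(G)$-modules, the kernel of $\mu$ is a quotient and the cokernel of $\mu$ is a submodule of $K_*((\sN\otimes B)\rtimes_rG)$. Since $\sN\otimes B$ is weakly contractible, theorem \ref{nil} a) applies.
\end{proof}

\section{K-amenability and the Gamma-element}

We first recall why the Gamma-element of a discrete group is tempered (compare \cite{Tu}, \cite{EN}). For such a group one has $R(\Gamma)=KK(C^*\Gamma,\C)$, and the tempered classes are those which come from $KK(C^*_r\Gamma,\C)$.

\begin{lemma}\label{converse}
Let $\Gamma$ be a countable discrete group which has a Gamma-element. Then $\gamma$ is tempered and restricts to $1$ on every finite subgroup.
\end{lemma}

\begin{proof}
Let $j$ and $j_r$ be the full and the reduced descent functor, and let $\lambda_A:A\rtimes\Gamma\to A\rtimes_r\Gamma$ be the canonical natural transformation between them. The objects for which $\lambda_A$ is a $KK$-equivalence form a localizing subcategory. It contains the algebras induced from finite subgroups, and hence $\sP$. If $\tau:C^*\Gamma\to\C$ is the trivial representation, then
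$$\gamma\,=\,\tau\circ j(\sd)\circ j(\eta)\,=\,\tau\circ j(\sd)\circ\lambda_{\sP}^{-1}\circ j_r(\eta)\circ\lambda_{\C}.$$
So $\gamma$ is tempered. Over a finite subgroup $\sd$ is invertible, and $\eta$ is its inverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro2}]
Let $x$ be tempered and invertible on every compact subgroup. A cone $C$ of $x:\C\to\C$ is then weakly contractible. By theorem \ref{MN} b) we have $C\otimes\sP\simeq0$, so $x$ acts invertibly on $\sP$. Theorem \ref{nil} c) gives $KK^G_*(\sN,\sP)=0$. By (\ref{dirac}), composition with $\sd$ is a bijection
$$KK^G(\C,\sP)\,\longrightarrow\,KK^G(\sP,\sP).$$
The preimage of $1_{\sP}$ is the required class $\eta$.

The converse for discrete groups is lemma \ref{converse}. If $\Gamma$ is torsion-free, then only the trivial subgroup has to be considered. The restriction of $x$ to it is the index of $x$, that is, its pairing with $[1]\in K_0(C^*_r\Gamma)$.
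\end{proof}

For torsion-free groups the existence of a Gamma-element thus depends only on the reduced $C^*$-algebra. There is also a version for other values of the index.

\begin{cor}\label{index}
Let $\Gamma$ be a countable torsion-free group.
\begin{itemize}
\item[a)] Suppose that there is a unital $*$-homomorphism $C^*_r\Gamma\to C^*_r\Lambda$, where $\Lambda$ is a countable group with a Gamma-element. Then $\Gamma$ has a Gamma-element.
\item[b)] Suppose that $C^*_r\Gamma$ carries an even Fredholm module of index $d\neq0$. Then, for all coefficients, every element of the kernel of (\ref{assembly}) is annihilated by a power of $d$. In particular the assembly map is rationally injective.
\end{itemize}
\end{cor}

\begin{proof}
a) By lemma \ref{converse} there is a Fredholm module of index one over $C^*_r\Lambda$. Pull it back and apply theorem \ref{intro2}.

b) Let $x\in R(\Gamma)$ be the class of the module. Since $x-d$ restricts to zero on the trivial group, the mapping telescope $T$ of $x-d:\C\to\C$ is weakly contractible. So $T\otimes\sP\otimes B\simeq0$. Passing to the $K$-theory of the crossed product, we see that $x-d$ acts locally nilpotently on $K_*^{top}(\Gamma,B)$. By theorem \ref{intro3}, $x$ acts locally nilpotently on the kernel of $\mu$. Hence so does $d=x-(x-d)$.
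\end{proof}

\begin{remark}
{\rm A finitely generated torsion-free group whose assembly map is not rationally injective is constructed in \cite{OA}. By corollary \ref{index}, every Fredholm module over the reduced $C^*$-algebra of that group has index zero.}
\end{remark}

We can now prove the main result, which contains theorem \ref{intro1}.

\begin{theorem}
Let $G$ be a second countable locally compact K-amenable group. Then $G$ has a Gamma-element and $\gamma=1\in R(G)$. The assembly map
\begin{equation}
\mu:\,K_*^{top}(G,B)\,\longrightarrow\,K_*(B\rtimes_rG)
\end{equation}
is bijective for every separable $G$-$C^*$-algebra $B$, and $C^*_rG$ is $KK$-equivalent to a commutative $C^*$-algebra. Conversely, a countable discrete group with $\gamma=1$ is K-amenable.
\end{theorem}

\begin{proof}
By hypothesis the class $x=1$ is tempered. It acts invertibly on the weakly contractible object $\sN$. So theorem \ref{nil} b) gives
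\begin{equation}
\sN\,\simeq\,0\quad\text{in }KK^G .
\end{equation}
Thus $\sd$ is invertible, and $\eta=\sd^{-1}$ yields $\gamma=1$. The assembly map is bijective by theorem \ref{MN} c). Moreover $C^*_rG$ is $KK$-equivalent to $\sP\rtimes_rG$, which lies in the bootstrap class by \cite{MN}, Proposition 9.5. The converse follows from lemma \ref{converse}.
\end{proof}

\end{document}
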